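\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\setlist[enumerate]{label=\normalfont(\alph*),itemsep=0pt,topsep=2pt}

\newtheorem{thm}{Theorem}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rmk}[Thm]{Remark}
\newtheoremstyle{para}{1em}{1em}{}{}{\bfseries}{.}{ }{\thmnumber{#2}}
\theoremstyle{para}
\newtheorem{Par}[Thm]{}

\newcommand{\Ql}{\mathbf Q_\ell}
\newcommand{\sC}{\mathscr C}
\newcommand{\sE}{\mathscr E}
\newcommand{\sV}{\mathscr V}
\newcommand{\sP}{\mathscr P}
\newcommand{\sB}{\mathscr B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\DD}{\mathbf D}
\newcommand{\gr}{^{\operatorname{gr}}}
\newcommand{\RG}{\operatorname{R}\!\Gamma}
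\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\im}{im}

\title{Exit paths on Schubert varieties,\\ and flag varieties for all Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-3em}

\begin{abstract}\noindent
We compute the $\Ql$-homotopy type of the exit path category of a Schubert variety, in any characteristic, from its moment graph. The same result holds for other varieties with an affine paving and a suitable torus action. The answer is the category of stalk functors on an elementary tensor category. It is defined over $\mathbf Q$, and it makes sense for an arbitrary moment graph. This gives every Coxeter group a flag variety in the form of a stratified real homotopy type. It satisfies Verdier duality, and its local intersection cohomology is given by the Kazhdan--Lusztig polynomials. For non-crystallographic groups, no stratified topological space has this homotopy type.
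\end{abstract}

\section*{Introduction}
Let $X$ be a variety with an action of a torus $T$ over an algebraically closed field $k$, and let $X \to S$ be a stratification by $T$-stable affine spaces $j_v \colon X_v \hookrightarrow X$. Suppose that each stratum contains an attractive fixed point, that there are finitely many one-dimensional orbits, and that pushforward from a stratum preserves constructibility. We then call $X$ a \emph{GKM variety}; see \ref{Par GKM}. Schubert varieties are the main examples. Write $D_S(X)$ for the category of $\Ql$-complexes whose cohomology sheaves are constant (equivalently, lisse and tame) on each stratum. We compute $D_S(X)$ together with its tensor product. This amounts to computing the $\Ql$-homotopy types of all spaces of exit paths in $X$, and their composition.

The fixed points and the invariant curves joining them form the \emph{moment graph} $\cG$ of $X$. Each edge $E \colon v \to w$ is labelled by a character $\alpha_E$, viewed in the polynomial ring $R = \Sym(X^*(T)\otimes \mathbf Q)$. A \emph{sheaf} on $\cG$ consists of finite free graded $R$-modules $M_v$ and maps $M_v \to M_w/\alpha_E M_w$. We call it \emph{admissible} if it has a stalkwise split embedding into a sheaf in which every element of every stalk $M_v$ extends to a section over $S_{\geq v}$. Admissible sheaves are closed under the stalkwise tensor product.

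\begin{thm}\label{Thm main}
Let $X$ be a GKM variety over $k$ with moment graph $\cG$, and let $\ell$ be a prime invertible in $k$. There is a symmetric monoidal equivalence, compatible with stalks,
\[
\Ind D_S(X) \simeq \Rep\big(\Pi(\cG)_{\Ql}\big),
\]
where $\Pi(\cG)$ is a category enriched in rational homotopy types, with object set $S$ and
\[
\Hom(v,w) = \begin{cases} \Spec A(v,w), & v \leq w,\\ \varnothing, & v \not\leq w.\end{cases}
\]
Here $A(v,w) = \bigoplus_p \big(A\gr(v,w) \otimes^{\mathbf L}_R \mathbf Q\big)_p[-2p]$, and $A\gr(v,w)$ is the graded commutative dg $R$-algebra classifying monoidal natural transformations $M_v \to M_w$ on admissible sheaves. Composition is composition of transformations. In particular, $(\operatorname{R}\!j_{w*}\Ql)_v \simeq A(v,w) \otimes \Ql$ as commutative dg algebras.
\end{thm}

Thus the answer depends neither on $\ell$ nor on the characteristic. For a flag variety, it computes the cochain algebra of each open Richardson variety from the labelled Bruhat graph of the corresponding interval; see Corollary \ref{Cor Richardson}.

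The definition of $\Pi(\cG)$ does not mention $X$. We may therefore apply it to the Bruhat graph of any Coxeter group, for instance $H_4$. Write $|w|$ for the length of $w$, and $P_{v,w}$ and $R_{v,w}$ for the polynomials of Kazhdan and Lusztig \cite{KL79}.

\begin{thm}\label{Thm main Coxeter}
Every Coxeter group $W$ of finite rank has a stratified real homotopy type $\Pi_W$, with contractible strata indexed by the Bruhat order, such that:
\begin{enumerate}
\item The space of exit paths from $v$ to $w \geq v$ is connected, and its graded Euler characteristic is $q^{|w|-|v|}R_{v,w}(q^{-1})$.
\item Verdier duality holds on each finite closed union of strata. If $W$ is finite, then $\Pi_W$ is an oriented homology manifold whose cohomology ring is the coinvariant algebra.
\item The intersection complex of the closure of the stratum $w$ has stalks with Poincar\'e polynomials $P_{v,w}(t^2)$, and its cohomology is the Soergel module of $w$.
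\item If $W$ is the Weyl group of a reductive group $G$, then $\Pi_W$ has a $\mathbf Q$-form whose extension to $\Ql$ is the fundamental category of $G/B$.
\end{enumerate}
\end{thm}

Soergel bimodules behave like the intersection cohomology of Schubert varieties for every Coxeter group, but no underlying geometric object has been available; see the introduction of \cite{EW} and the survey \cite{BP}. Theorem \ref{Thm main Coxeter} provides one. Real homotopy types cannot be replaced by spaces here (Remark \ref{Rmk no space}). The proof uses the theorem of Elias and Williamson \cite{EW}, so it does not give a new proof of positivity of the $P_{v,w}$.

The description of constructible sheaves by exit paths, or \emph{exodromy}, is due to MacPherson, Treumann \cite{Treumann}, and Lurie \cite[App.\ A]{HA} in topology, and to Barwick, Glasman, and Haine \cite{BGH} for schemes. Our starting point is van Dobben de Bruyn's computation for toric varieties \cite{vDdB}, which calls for such computations on other stratified varieties. As there, we work with the category of fibre functors and use contracting $\mathbf G_m$-actions. On a flag variety, however, the spaces of exit paths are connected. The fundamental $1$-category is just the Bruhat order, and the remaining information lies in their homotopy types.

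As a linear category, $D_S(X)$ is well understood: see \cite{BGS,Schnurer} for flag varieties and \cite{GKM,BM,FW} for moment graphs. Following Achar and Riche \cite{AR}, Makisumi \cite{Makisumi} constructed recollement on complexes of Braden--MacPherson sheaves for any moment graph; see also \cite{ARV}. Eberhardt and Stroppel \cite{ES} describe the composition of extensions of standard sheaves through the geometry of Richardson varieties. The linear category knows the cohomology groups of the spaces of exit paths. Their cup products and homotopy types are encoded in the pointwise tensor product, for which we know no earlier combinatorial description. The obstacle is that Braden--MacPherson sheaves are not closed under tensor products. The main new observation is that they are the injective objects among admissible sheaves, which are.

Section 1 fixes notation for fundamental categories, and section 2 constructs $\Pi(\cG)$. We prove Theorem \ref{Thm main} in section 3 and Theorem \ref{Thm main Coxeter} in section 4.

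\section{Notation for fundamental categories}
\begin{Par}
Let $K$ be a field of characteristic $0$, let $V$ be a finite-dimensional $K$-vector space, and let $R = \Sym V$. We call its grading the \emph{grade}, to distinguish it from cohomological degree, and put $V$ in grade $1$. The twist $R(-n)$ is generated in grade $n$. Morphisms preserve the grade, and $\Hom^\bullet(M,N) = \bigoplus_n \Hom(M,N(n))$.

A \emph{tensor category} is a presentably symmetric monoidal stable $\infty$-category, and a \emph{tensor functor} is a symmetric monoidal functor preserving colimits. The base $\sV$ will be either $D(K)$ or the derived category $D\gr(R)$ of graded $R$-modules. Commutative algebras in $\sV$ are modelled by commutative dg algebras, and we write $\Spec A$ for $A$ viewed in the opposite category. A \emph{$K$-homotopy type} is an object $\Spec A$, for a commutative algebra $A$ in $D(K)$ with $H^{<0}(A) = 0$. These are the affine stacks of \cite{Toen}. The $K$-homotopy type of a space $Y$ is $\Spec C^*(Y,K)$.
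\end{Par}

\begin{Par}\label{Par cellular}
Let $S$ be a finite poset. An \emph{$S$-cellular category} over $\sV$ is a tensor category $\sC$ under $\sV$ with $\sV$-linear tensor functors $j_v^* \colon \sC \to \sV$ for $v \in S$, called \emph{stalks}, such that:
\begin{enumerate}[label=\normalfont(\roman*)]
\item the right adjoints $j_{v*}$ preserve colimits;
\item the $j_v^*$ are jointly conservative;
\item the commutative algebra $A(v,w) = j_v^*j_{w*}\mathbf 1$ is $0$ if $v \not\leq w$, and is $\mathbf 1$ if $v = w$.
\end{enumerate}
Since $\sV$ is generated by invertible objects, the $j_{w*}$ are $\sV$-linear. So $j_v^*j_{w*} = A(v,w) \otimes -$. We put $\nabla_w = j_{w*}\mathbf 1$, and write $j^* \colon \sC \to \sV^S$ for the product of the stalks and $j_*$ for its right adjoint.
\end{Par}

\begin{Par}
For a commutative algebra $A$ in $\sV$, consider the $\infty$-category of $\sV$-linear tensor functors from $\sC$ to $A$-modules, with monoidal transformations as morphisms. Let $\Pi(\sC)(A)$ be the full subcategory on the functors $A \otimes j_v^*$. We call $\Pi(\sC)$ the \emph{fundamental category} of $\sC$. The next lemma shows that it has objects of morphisms $\Hom(v,w) = \Spec A(v,w)$.

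A \emph{representation} of $\Pi(\sC)$ is a comodule over the comonad $j^*j_*$. In other words, it is a family $(M_v)$ in $\sV$ with maps $M_v \to A(v,w) \otimes M_w$ that are coherently compatible with composition. If $\sV = D(K)$ and all $\Spec A(v,w)$ are $K$-homotopy types, we call $\Pi(\sC)$ a \emph{stratified $K$-homotopy type} with contractible strata.
\end{Par}

\begin{Lemma}\label{Lem exodromy}
Let $\sC$ be an $S$-cellular category over $\sV$.
\begin{enumerate}
\item\label{item rep} The space of maps $v \to w$ in $\Pi(\sC)(A)$ is the space of algebra maps $A(v,w) \to A$. Composition is given by the comultiplication of $j^*j_*$.
\item\label{item comonadic} The stalks induce an equivalence $\sC \simeq \Rep \Pi(\sC)$.
\item\label{item base change} Let $\sV \to \sV'$ be a tensor functor between two such bases. Then $\sC \otimes_{\sV} \sV'$ is $S$-cellular. Base change preserves the algebras $A(v,w)$, and the $\sV$-valued mapping objects $\RHom^\bullet(M,N)$ for compact $M$.
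\end{enumerate}
\end{Lemma}

This is formal Tannakian reconstruction. The proof of \ref{item comonadic} is a nilpotence argument of the kind used in \cite[\S3]{Mathew}.

\begin{proof}
\ref{item rep} A map $v \to w$ is a transformation $j_v^* \to A \otimes j_w^*$ of $\sV$-linear lax symmetric monoidal functors $\sC \to \sV$. Passing to mates for $j_w^* \dashv j_{w*}$, this is a transformation $j_v^*j_{w*} \to A \otimes -$ of such functors $\sV \to \sV$. These are the algebra maps $A(v,w) \to A$. The mate of a composite $u \to v \to w$ is obtained by inserting the unit $\operatorname{id} \to j_{v*}j_v^*$.

\ref{item comonadic} Let $J$ be the fibre of $\operatorname{id} \to j_*j^*$. Suppose the stalks of $M$ vanish outside a lower set $Z$, and let $w \in Z$ be maximal. By (iii), the stalks of $j_*j^*M$ also vanish outside $Z$, and $M \to j_*j^*M$ is an equivalence at $w$. So $JM$ is supported on $Z \setminus \{w\}$. With (ii), this gives $J^{|S|} = 0$.

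By the Barr--Beck theorem \cite[Thm.\ 4.7.3.5]{HA}, we must show that $j^*$ preserves the limit of a $j^*$-split cosimplicial object $M^\bullet$. There are fibre sequences $J^{n+1}M^\bullet \to J^nM^\bullet \to J^nj_*j^*M^\bullet$. The last term is split, so its limit is preserved by every functor. The claim follows by descending induction on $n$.

\ref{item base change} The adjunctions $j_v^* \dashv j_{v*}$ and $- \otimes M \dashv \RHom^\bullet(M,-)$ consist of $\sV$-linear functors preserving colimits, so they survive base change. So does the equation $J^{|S|} = 0$. It implies (ii), since $j^*N = 0$ gives $JN = N$.
\end{proof}

\begin{Par}\label{Par examples}
Let $X \to S$ be a variety over an algebraically closed field, stratified by affine spaces, and assume that each $\operatorname{R}\!j_{w*}\Ql$ lies in $D_S(X)$. We view $D_S(X)$ as a symmetric monoidal $\infty$-category as in \cite{HRS}. Since affine space is acyclic, $\Ind D_S(X)$ is $S$-cellular over $D(\Ql)$. The algebra $A(v,w) = (\operatorname{R}\!j_{w*}\Ql)_v$ is the cochain algebra of the \'etale link of $X_v$ in $X_w$. We call $\Pi(\Ind D_S(X))$ the fundamental category of $X$.

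For a Whitney stratification over $\mathbf C$, one has $\Ind D_S(X) \simeq \Fun(\operatorname{Exit}(X,S),D(\Ql))$ by \cite[6.1.2]{BBD} and topological exodromy \cite[Thm.\ A.9.3]{HA}, \cite{PT}. Then $j_{w*}$ is a right Kan extension, so $A(v,w) = C^*(\Map(v,w),\Ql)$. Thus the fundamental category is the exit path category with each mapping space replaced by its $\Ql$-homotopy type.
\end{Par}

\begin{Par}\label{Par degrading}
The \emph{degrading} functor $\sigma \colon D\gr(R) \to D(K)$ is given by
\[
\sigma M = \bigoplus_p \big(M \otimes^{\mathbf L}_R K\big)_p[-2p].
\]
As all shifts are even, this formula is symmetric monoidal already on complexes of free modules. Hence $\sigma$ is a tensor functor. It turns the twist $(n)$ into the shift $[2n]$, and $H^*(\sigma M)$ retains a decomposition by grade.
\end{Par}

\section{Sheaves on moment graphs}
\begin{Par}
A \emph{moment graph} $\cG$ over $V$ is a finite poset $S$ with finitely many edges $E \colon v \to w$, where $v < w$, each labelled by a nonzero $\alpha_E \in V$ given up to scalar. A \emph{sheaf} $M$ on $\cG$ consists of finite free graded $R$-modules $M_v$ for $v \in S$ and $R$-linear maps $\rho_E \colon M_v \to M_w/\alpha_EM_w$ for the edges. A \emph{section} over $U \subseteq S$ is a family $(m_v)_{v \in U}$ with $\rho_E(m_v) = m_w \bmod \alpha_E$ for every edge with both ends in $U$. We write $\Gamma(U,M)$ for the module of sections, and $\Gamma(M) = \Gamma(S,M)$.

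Tensor products and exact sequences are defined stalkwise. The unit $\cO$ has all stalks $R$. Let $\Delta_v$ be the sheaf with stalk $R$ at $v$ and $0$ elsewhere. A \emph{subsheaf} is always required to be a direct summand on each stalk, so that the quotient is again a sheaf. For an upper set $U$, the stalks of $M$ on $U$ form a subsheaf $M_U$.

We fix an enumeration $v_1,v_2,\ldots$ of $S$ such that each $U_i = \{v_1,\ldots,v_i\}$ is an upper set.
\end{Par}

\begin{Par}
A sheaf $N$ is \emph{generated} if $\Gamma(S_{\geq v},N) \to N_v$ is surjective for all $v$. A sheaf is \emph{admissible} if it is isomorphic to a subsheaf of a generated sheaf. Write $\sE = \sE(\cG)$ for the category of admissible sheaves.
\end{Par}

\begin{Lemma}\label{Lem admissible}
The category $\sE$ contains $\cO$ and the $\Delta_v$. It is closed under twists, finite direct sums, tensor products, subsheaves, and quotients.
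\end{Lemma}

\begin{proof}
The sheaves $\cO$ and $\Delta_v$ are generated, as are twists, sums, and quotients of generated sheaves. A tensor product of two sections is a section, so generated sheaves are closed under tensor products. Subsheaves $M \subseteq N$ and $M' \subseteq N'$ give subsheaves $M \oplus M' \subseteq N \oplus N'$ and $M \otimes M' \subseteq N \otimes N'$. Subsheaves $L \subseteq M \subseteq N$ give subsheaves $L \subseteq N$ and $M/L \subseteq N/L$.
\end{proof}

\begin{Par}\label{Par BM}
For a sheaf $B$ and a vertex $v$, consider the maps
\[
B_v \xrightarrow{\ \rho_v\ } \bigoplus_{E \colon v \to w} B_w/\alpha_EB_w \xleftarrow{\ u_v\ } \Gamma(S_{>v},B).
\]
Then $B$ is generated if and only if $\im \rho_v \subseteq \im u_v$ for all $v$. It is a \emph{Braden--MacPherson sheaf}, or \emph{BM sheaf}, if $\im \rho_v = \im u_v$ for all $v$. Write $\sB \subseteq \sE$ for the category of BM sheaves. The \emph{costalk} of $B$ is $B^v = \ker \rho_v = \Hom^\bullet(\Delta_v,B)$.

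For $w \in S$, there is a BM sheaf $B(w)$ defined by descending induction \cite{BM}. Its stalk is $R$ at $w$ and $0$ at $v \not\leq w$. For $v < w$, one takes $\rho_v$ to be a minimal free cover of $\im u_v$. The construction at $v$ involves only the interval $[v,w]$. All stalks lie in grades $\geq 0$, so by minimality $B(w)^v$ lies in grades $\geq 1$ for $v < w$.
\end{Par}

For maps between BM sheaves, the lifting argument in the next lemma is due to Fiebig \cite[Prop.\ 5.1]{FiebigVerma}, and part \ref{item decomposition} is well known. We need it for all admissible sheaves.

\begin{Lemma}\label{Lem injective}
Let $B$ be a BM sheaf and $N$ an admissible sheaf.
\begin{enumerate}
\item\label{item extension} If $M \subseteq N$ is a subsheaf, then every map $M \to B$ extends to $N$.
\item\label{item filtration} The module $\Hom^\bullet(N,B)$ has a finite filtration, natural in $N$, with graded pieces $\Hom_R^\bullet(N_v,B^v)$ for $v \in S$.
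\item\label{item resolution} There is a finite exact sequence $0 \to N \to C^0 \to \ldots \to C^n \to 0$ in which each $C^i$ is a sum of twists of sheaves $B(w)$.
\item\label{item decomposition} The sheaf $B$ is a sum of twists of sheaves $B(w)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
\ref{item extension} Enlarging $N$, we may assume it is generated. We define the extension $f$ by descending induction, so suppose it is given on $S_{>v}$. Choose a homogeneous basis of a complement of $M_v$ in $N_v$. Each basis element $n$ is the value of a homogeneous section $s$ over $S_{\geq v}$. Then $f(s|_{S_{>v}})$ is a section of $B$. Its image under $u_v$ is $\rho_v(b)$ for some $b \in B_v$ of the same grade, and we set $f(n) = b$. The resulting map commutes with $\rho_v$.

\ref{item filtration} Filter by the maps that vanish on $U_i$, and let $v = v_i$. A map vanishing on $U_{i-1}$ sends $N_v$ into $B^v$. Conversely, any map $N_v \to B^v$ defines a map $N_{U_i} \to B$ that is zero away from $v$, and this extends to $N$ by \ref{item extension}.

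\ref{item resolution} By \ref{item filtration}, for each $w$ there is a map $N \to N_w \otimes B(w)$ that is the identity at $w$. Together they make $N$ a subsheaf of $C^0 = \bigoplus_w N_w \otimes B(w)$. Let $Z$ be the smallest lower set containing the support of $N$. Then $C^0/N$ is admissible, is supported on $Z$, and vanishes at the maximal elements of $Z$. We conclude by induction on $Z$.

\ref{item decomposition} Let $w$ be maximal in the support of $B$, and put $B' = B_w \otimes B(w)$. Both $B$ and $B'$ contain $B_w \otimes \Delta_w$, so \ref{item extension} gives maps $B' \to B \to B'$ that are the identity at $w$. If the composite is invertible on $S_{>v}$ for some $v<w$, then it induces an automorphism of $\im u_v$, and hence of the minimal cover $B'_v$. So it is invertible, and $B'$ splits off. The complement is a BM sheaf of smaller total rank.
\end{proof}

\begin{Par}\label{Par C}
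We now pass to the derived category of $\sE$. Under Day convolution, additive presheaves of spectra on $\sE$ form the tensor category freely generated by the additive symmetric monoidal category $\sE$ \cite[\S4.8.1]{HA}. Write $h_M = \Hom(-,M)$. Let $\sC\gr(\cG)$ be the full subcategory of presheaves that take short exact sequences to fibre sequences.

This is the localisation at the maps $\operatorname{cofib}(h_L \to h_M) \to h_{M/L}$ for subsheaves $L \subseteq M$. That set of maps is stable under tensoring with any $h_N$, so $\sC\gr(\cG)$ is a tensor category \cite[Prop.\ 2.2.1.9]{HA}. Tensor functors out of it are the same as exact symmetric monoidal functors out of $\sE$. We denote the image of $M \in \sE$ again by $M$.

For the graph with one vertex, we get $D\gr(R)$. Hence the functors $N \mapsto N \otimes \cO$ and $M \mapsto M_v$ make $\sC\gr(\cG)$ a tensor category under $D\gr(R)$ with stalk functors $j_v^*$. Using $\sigma$, we define
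\[
\sC(\cG) = \sC\gr(\cG) \otimes_{D\gr(R)} D(K).
\]
\end{Par}

\begin{Thm}\label{Thm graph}
Let $\cG$ be a moment graph.
\begin{enumerate}
\item\label{item Kb} The category $\sC\gr(\cG)$ is the derived category of modules over $\sB$. Its compact objects form $K^b(\sB)$, which is therefore symmetric monoidal.
\item\label{item nabla} There is a map $B(w) \to \nabla_w$ whose fibre has a finite filtration with graded pieces $B(w)^v \otimes^{\mathbf L}_R \nabla_v$ for $v < w$. In particular, $\nabla_w$ is a bounded complex of sums of twists of the $B(x)$ with $x \leq w$.
\item\label{item is cellular} The categories $\sC\gr(\cG)$ and $\sC(\cG)$ are $S$-cellular.
\item\label{item coconnective} Write $A\gr(v,w)$ and $A(v,w) = \sigma A\gr(v,w)$ for their algebras. Then $H^*(A(v,w))$ is finite-dimensional, and its part of grade $p$ lies in degrees $i$ with $p \leq i \leq 2p$. Moreover, $H^0(A(v,w))$ is the part of $B(w)_v$ of grade $0$.
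\end{enumerate}
Thus $\Pi(\cG) = \Pi(\sC(\cG))$ is a stratified $K$-homotopy type, and $\sC(\cG) \simeq \Rep \Pi(\cG)$.
\end{Thm}

\begin{proof}
\ref{item Kb} The subcategory $\sC\gr(\cG)$ is closed under colimits of presheaves. An object $M \in \sE$ corepresents evaluation at $M$, so these objects are compact generators. If $B$ is a BM sheaf, then $h_B$ already lies in $\sC\gr(\cG)$ by Lemma \ref{Lem injective}\ref{item extension}. Hence $\RHom(M,B) = \Hom(M,B)$ for $M \in \sE$. By Lemma \ref{Lem injective}\ref{item resolution}, the BM sheaves generate. This proves the first claim and identifies the compact objects. They are closed under tensor products because $\sE$ is.

\ref{item nabla} For $N \in D\gr(R)$, the object $j_{v*}N$ is the presheaf $M \mapsto \RHom_R(M_v,N)$. So $j_{v*}$ preserves colimits, and $j_{v*}N = N \otimes^{\mathbf L}_R \nabla_v$. Lemma \ref{Lem injective}\ref{item filtration} filters $B(w)$ by the objects $j_{v*}B(w)^v$. These vanish unless $v \leq w$, and the top quotient is $j_{w*}R$. The second claim follows by induction on $w$, since $B(w)^v$ has a finite free resolution.

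\ref{item is cellular} We have just checked condition (i) of \ref{Par cellular}, and (iii) follows from \ref{item nabla} by induction on $w$. The subsheaves $\cO_{U_i}$ filter $\cO$ with graded pieces $\Delta_v$. So every object $M$ is filtered by the objects $\Delta_v \otimes M$. We have $\Delta_v \otimes M \simeq \Delta_v \otimes^{\mathbf L}_R j_v^*M$, because both sides preserve colimits and agree on $\sE$. This proves (ii), and shows that the twists of the $\Delta_v$ generate. For $\sC(\cG)$, apply Lemma \ref{Lem exodromy}\ref{item base change}.

\ref{item coconnective} Call a perfect complex $N$ over $R$ \emph{positive} if $\Tor_j^R(N,K)_p \neq 0$ implies $0 \leq j \leq p$. Positive complexes are closed under extensions and tensor products. The stalks of $B(w)$ are positive. For $x < w$, the module $B(w)^x$ lies in grades $\geq 1$, so its $\Tor_j$ lies in grades $\geq j+1$, and $B(w)^x[1]$ is positive. By \ref{item nabla} and induction on $w$, the complex $A\gr(v,w)$ is positive, and it agrees with $B(w)_v$ in grade $0$. Finally, $\sigma$ places $\Tor_j(-,K)_p$ in degree $2p-j$.
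\end{proof}

By Lemma \ref{Lem exodromy}\ref{item rep} and the universal property in \ref{Par C}, the algebra $A\gr(v,w)$ classifies coherent $R$-linear monoidal transformations $A \otimes_R M_v \to A \otimes_R M_w$ of functors of $M \in \sE$. This is the description in Theorem \ref{Thm main}. It is local on the graph:

\begin{Lemma}\label{Lem local}
Let $\cG$ be a moment graph over $V$.
\begin{enumerate}
\item\label{item convex} If $\cG'$ is the subgraph induced on a convex subset $S' \subseteq S$, then $\Pi(\cG')$ is the full subcategory of $\Pi(\cG)$ on $S'$.
\item\label{item scalars} Let $K \subseteq K'$ and $V \otimes_K K' \subseteq V'$, and let $\cG'$ be $\cG$ viewed over $V'$. Then $\Pi(\cG') = \Pi(\cG)_{K'}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In both cases there is an evident exact monoidal functor $r \colon \sE(\cG) \to \sE(\cG')$ compatible with stalks. We must show that the natural map $r\nabla_w \to \nabla'_w$ is an equivalence for each vertex $w$ of $\cG'$. This can be tested with $\RHom^\bullet(\Delta_v,-)$ for $v$ in $\cG'$. On either graph, $\RHom^\bullet(\Delta_v,\nabla_w)$ is the unit if $v = w$ and $0$ otherwise. By Theorem \ref{Thm graph}\ref{item nabla}, it therefore suffices to show that $rB(x)$ is a BM sheaf for $x \leq w$, with costalks induced from those of $B(x)$.

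In \ref{item convex}, convexity shows that $rB(x)$ is the sheaf $B(x)$ of $\cG'$ if $x \in S'$ and is zero otherwise, and the costalks at points of $S'$ are unchanged. In \ref{item scalars}, the map $R \to \Sym V'$ is flat and preserves minimal covers.
\end{proof}

\begin{Rmk}
For a single edge $v \to w$ with label $\alpha$, the object $\nabla_w$ is the cone of $\alpha \colon \Delta_v(-1) \to \cO$. So $A\gr(v,w) = R/\alpha$, and $A(v,w)$ is an exterior algebra on one class of degree $1$. This is the circle of exit paths from a point of $\mathbf P^1$.

In general, the products can be found by finite linear algebra. Represent $\nabla_w$ by a bounded complex $C$ of BM sheaves. The finite-dimensional complex $\Hom(C^{\otimes n},C)$ computes $\RHom(\nabla_w^{\otimes n},\nabla_w) = K$. So there is a chain map $C \otimes C \to C$, unique up to homotopy, that induces the multiplication of $R$ at $w$. Its stalk at $v$ gives the product on $A(v,w)$, and the complexes for larger $n$ supply the higher homotopies.
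\end{Rmk}

\section{\'Etale sheaves on GKM varieties}
In this section, $K = \Ql$. The comparison with geometry has two steps:
\begin{itemize}
\item Localisation for the torus action computes maps from any pointwise pure complex to an intersection complex on the moment graph.
\item Over a finite field, the mapping spaces between complexes with pure Tate stalks are discrete. This realises $\sE$ as a full monoidal subcategory of $\ell$-adic complexes, so that no higher coherences have to be constructed.
\end{itemize}
The first step follows the method of \cite{CS,GKM,BM}. The second is a form of the principle that purity implies formality; compare \cite[\S5.3]{WeilII} and \cite{SW}.

\begin{Par}\label{Par GKM}
Let $k$ be algebraically closed, and let $T$ be a torus over $k$. A \emph{GKM variety} is a separated $T$-scheme $X$ of finite type with a continuous map to a finite poset $S$, whose fibres $X_v$ are $T$-stable, such that:
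\begin{enumerate}[label=\normalfont(\roman*)]
\item each $X_v$ is an affine space;
\item each $X_v$ lies in a $T$-stable affine open $N_v \subseteq X$ that some cocharacter of $T$ contracts to a point $v \in X_v$;
\item there are finitely many one-dimensional orbits;
\item each $\operatorname{R}\!j_{w*}\Ql$ lies in $D_S(X)$.
\end{enumerate}
For example, let $G$ be reductive. Any closed union of Schubert cells in $G/P$ is a GKM variety. One obtains $N_v$ from the translate by $v$ of the big opposite cell, and (iv) holds because the cells are orbits of a Borel subgroup with connected stabilisers.
\end{Par}

\begin{Par}
The fixed points of $T$ are the points $v \in S$. A one-dimensional orbit $O \subseteq X_w$ has $w$ as its limit at one end. If the limit at the other end exists, it is a fixed point $v \leq w$, and $v \neq w$ because $N_w$ is affine. In that case, $O$ defines an edge $v \to w$. Its label is a nontrivial character that is trivial on the stabiliser of $O$. This is the \emph{moment graph} $\cG$ of $X$. It is defined over $X^*(T) \otimes \mathbf Q$. By Lemma \ref{Lem local}\ref{item scalars}, we may work over $V = X^*(T) \otimes \Ql$.
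\end{Par}

\begin{Lemma}\label{Lem spreading}
For every GKM variety $X$, there is a GKM variety $X'$ over the algebraic closure of a finite field, with the same moment graph, and a symmetric monoidal equivalence $D_S(X) \simeq D_S(X')$ compatible with stalks.
\end{Lemma}

\begin{proof}
We argue as in \cite[\S6.1]{BBD}. Spread out all the data over a finitely generated regular $\mathbf Z[1/\ell]$-algebra $\Lambda \subseteq k$. After localising $\Lambda$, all geometric fibres satisfy (i)--(iii) and have the same moment graph. By generic base change \cite[Th.\ finitude, Thm.\ 1.9]{SGA45}, we may also assume that each $\operatorname{R}\!j_{w*}\mathbf Z/\ell$ commutes with base change and has locally constant cohomology on the strata. The same then holds for $\mathbf Z/\ell^n$ and $\Ql$.

Let $\Lambda'$ be the strict henselisation of $\Lambda$ at a closed point, embedded in $k$, and let $X'$ be the special fibre. A lisse sheaf on $\mathbf A^n_{\Lambda'}$ that is constant on $\mathbf A^n_k$ is constant. Indeed, the fundamental group of the generic fibre surjects onto that of $\mathbf A^n_{\Lambda'}$, and it is generated by its geometric part and the image of the zero section. So (iv) holds over $\Lambda'$, and hence for $X'$.

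Consider the pullbacks $D_S(X) \leftarrow D_S(X_{\Lambda'}) \to D_S(X')$. All three categories are generated by the $j_{v!}\Ql$, and also by the $\operatorname{R}\!j_{w*}\Ql$, and both families are preserved. In each category, $\RHom(j_{v!}\Ql,\operatorname{R}\!j_{w*}\Ql)$ is $\Ql$ if $v = w$ and $0$ otherwise. So both pullbacks are equivalences.
\end{proof}

\begin{Par}\label{Par finite field}
From now on, let $k = \overline{\mathbf F}_q$. Choose $q$ such that $X$ comes from a variety $X_0$ over $\mathbf F_q$, the torus is split, and the strata, the $N_v$, and the one-dimensional orbits are defined over $\mathbf F_q$. Write $D_{T,S}(X_0)$ for the $\infty$-category of $T$-equivariant complexes on $X_0$ whose underlying complex on $X$ lies in $D_S(X)$. Cohomology groups and $\Ext$ groups are taken over $k$, with their Frobenius action, and a subscript $T$ denotes the equivariant version. Choosing a basis of $\Ql(1)$ identifies $H^{2p}_T(\operatorname{pt})$ with $R_p$, and Frobenius acts on it by $q^p$.

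Besides the theory of weights \cite{WeilII}, \cite[\S5]{BBD}, we use three standard facts about an equivariant complex $M$.
\begin{enumerate}[label=\normalfont(\arabic*)]
\item\label{fact contraction} If a cocharacter contracts an affine $T$-variety $N$ to a point $v$, then $\RG(N,M) = M_v$ \cite{Springer}. The same then holds equivariantly.
\item\label{fact formal} If $H^*(Y,M)$ is \emph{pure}, meaning that $H^i$ is pure of weight $i$ for all $i$, then $H_T^*(Y,M)$ is a free $R$-module with $H^*_T(Y,M) \otimes_R \Ql = H^*(Y,M)$. Indeed, the Leray spectral sequence degenerates by weights.
\item\label{fact localisation} If all orbits in $Y$ have dimension $> c$, then $H_T^*(Y,\Ql)$ is killed by an ideal of $R$ of height $> c$. Indeed, $Y$ is a finite union of $T$-stable locally closed pieces that each map equivariantly to one of their orbits.
\end{enumerate}
\end{Par}

\begin{Par}
Call $M \in D_{T,S}(X_0)$ \emph{pointwise pure} if $H^*(M_v)$ is pure for all $v \in S$. Then $(\mu M)_v = H_T^*(M_v)$ is free. Choosing a basis shows that, over $k$, the equivariant complex $M|_{X_v}$ is a sum of shifts of the constant sheaf. For an edge $E \colon v \to w$ with orbit $O$, fact \ref{fact contraction} gives a map
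\[
\rho_E \colon (\mu M)_v = H_T^*(O \cup \{v\},M) \longrightarrow H_T^*(O,M) = (\mu M)_w/\alpha_E(\mu M)_w.
\]
This defines a sheaf $\mu M$ on $\cG$. We give degree $i$ the grade $i/2$, allowing half-integers until Lemma \ref{Lem IC}. Cup product gives $\mu M \otimes \mu N \cong \mu(M \otimes N)$.

Let $I_w$ be the intersection complex of $\overline{X_w}$, normalised to be $\Ql$ on $X_w$. It is pure of weight $0$, and it lies in $D_{T,S}(X_0)$ by (iv). For an upper set $U \subseteq S$, we write $M|_U$ for the restriction to the open preimage $X_U$ of $U$.
\end{Par}

\begin{Lemma}\label{Lem localisation}
The complex $I = I_w$ is pointwise pure. Let $M$ be pointwise pure, let $U \subseteq S$ be an upper set, and put $H = \Ext_T^*(M|_U,I|_U)$.
\begin{enumerate}
\item\label{item free} The $R$-module $H$ is free, with $H \otimes_R \Ql = \Ext^*(M|_U,I|_U)$, and $\Ext_T^*(M,I) \to H$ is surjective.
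\item\label{item mu} The map $\mu \colon H \to \Hom^\bullet(\mu M|_U,\mu I|_U)$ is an isomorphism.
\end{enumerate}
\end{Lemma}

\begin{proof}
The stalk of $I$ at $v$ has weights $\leq 0$, and $\RG(N_v,I)$ has weights $\geq 0$. They agree by \ref{fact contraction}, so $I$ is pointwise pure. By self-duality, $j_v^!I$ also has constant cohomology sheaves and a pure stalk.

\ref{item free} The strata give a filtration of $\RHom(M|_U,I|_U)$ with graded pieces $\RHom(j_v^*M,j_v^!I)$ for $v \in U$. These have pure cohomology, since $X_v$ is an affine space. So all connecting maps vanish. Hence $\Ext^*(M|_U,I|_U)$ is pure and is a quotient of $\Ext^*(M,I)$. Now use \ref{fact formal} and Nakayama's lemma.

\ref{item mu} Let $Y_c \subseteq X_U$ be the closed union of the orbits of dimension $\leq c$, and let $h$ be the inclusion of its complement. The third term in the long exact sequence for $H \to \Ext_T^*(M|_{Y_c},I|_{Y_c})$ is $\Ext_T^*(M|_U,h_!h^*I)$, which is a module over $H_T^*(X_U \setminus Y_c,\Ql)$. By \ref{fact localisation}, the kernel and cokernel of this restriction map are supported in codimension $> c$. Taking $c = 0$, we see that the free module $H$ embeds in
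\[
F = \bigoplus_{v \in U} \Hom_R^\bullet\big((\mu M)_v,(\mu I)_v\big).
\]
Now decompose $Y_1$ into fixed points and one-dimensional orbits $O$. Glueing gives an exact sequence
\[
\Ext_T^*(M|_{Y_1},I|_{Y_1}) \to F \oplus \bigoplus_O \Ext_T^*(M|_O,I|_O) \to \bigoplus_{(v,O)} \Hom_R^\bullet\big((\mu M)_v,H_T^*(O,I)\big),
\]
where the last sum is over pairs with $v \in U \cap \overline O$. If $O \subseteq X_x$, then the summand indexed by $O$ maps isomorphically to the summand indexed by $(x,O)$, since $M|_{X_x}$ is a sum of shifts of the constant sheaf. The other pairs $(v,O)$ are the edges $E$ in $U$, and they impose compatibility with $\rho_E$. So the image of the first term in $F$ is $H' = \Hom^\bullet(\mu M|_U,\mu I|_U)$.

Thus $H \subseteq H' \subseteq F$, and $H'/H$ is supported in codimension $\geq 2$. A free module is the intersection of its localisations at primes of height one, so $H = H'$.
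\end{proof}

This yields the theorem of Braden and MacPherson \cite{BM} in our setting, along with the action of Frobenius.

\begin{Lemma}\label{Lem IC}
We have $\mu I_w \cong B(w)$, and Frobenius acts on its part of grade $p$ by $q^p$.
\end{Lemma}

\begin{proof}
The cokernel of $H^i(X,I_w) \to H^i(N_v,I_w)$ is pure of weight $i$. It embeds in $H^{i+1}_{X \setminus N_v}(X,I_w)$, which has weights $\geq i+1$, so it is zero. By \ref{fact contraction}, Lemma \ref{Lem localisation}\ref{item free}, and Nakayama's lemma, $H_T^*(X,I_w) \to (\mu I_w)_v$ is surjective. So $\mu I_w$ is generated. Lemma \ref{Lem localisation} with $M = \Ql$ shows that every section over $S_{>v}$ extends to $S$. Hence $\mu I_w$ is a BM sheaf.

By the same lemma, its endomorphism ring is $\Ext_T^0(I_w,I_w) = \Ql$, so it is indecomposable. Its stalk at $w$ is $R$, so all its grades are integers, and Lemma \ref{Lem injective}\ref{item decomposition} identifies it with $B(w)$. Finally, the map given by $q^{-p}$ times Frobenius in grade $p$ is an $R$-linear endomorphism of $\mu I_w$. It is the identity at $w$, hence everywhere.
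\end{proof}

\begin{Lemma}\label{Lem Tate}
Let $\sP \subseteq D_{T,S}(X_0)$ be the full subcategory of pointwise pure complexes $M$ such that $\mu M$ has integral grades and Frobenius acts on its part of grade $p$ by $q^p$. Then all mapping spaces in $\sP$ are discrete, and $\mu$ is a symmetric monoidal equivalence $\sP \simeq \sE(\cG)$. Its inverse takes short exact sequences to fibre sequences.
\end{Lemma}

\begin{proof}
The category $\sP$ contains the unit and is closed under tensor products, and $\mu$ is symmetric monoidal on its homotopy category. By Lemma \ref{Lem IC}, it contains every finite sum $I$ of complexes $I_w(n)[2n]$. We first show that
\begin{equation}\label{Eq discrete}
\Map(N,M) \longrightarrow \Hom(\mu N,\mu M)
\end{equation}
is an equivalence for all $M, N \in \sP$.

Let $M = I$ be a sum as above. The mapping complex over $\mathbf F_q$ is the fibre of $1 - \operatorname{Frob}$ on the equivariant mapping complex over $k$. By Lemma \ref{Lem localisation}\ref{item mu}, the latter has cohomology only in even degrees $2p$, where Frobenius acts by $q^p$. So the fibre lies in degrees $0$ and $1$, and its $H^0$ is $\Hom(\mu N,\mu I)$. This proves the claim for $I$.

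For general $M$, we use induction on the smallest lower set $Z$ containing its support. Fix $w$, and let $U = \{v \mid v \not< w\}$. Since $w$ is minimal in $U$ and $B(w)|_U = \Delta_w$, the identity at $w$ defines a map $\mu M \to (\mu M)_w \otimes B(w)$ over $U$. It extends to $S$ by Lemma \ref{Lem localisation}. Summing over $w$ and using the previous case, we get a map $M \to I$ that makes $\mu M$ a subsheaf of $\mu I = \bigoplus_w (\mu M)_w \otimes B(w)$. In particular, $\mu M$ is admissible.

The cone $M'$ of this map lies in $\sP$, with $\mu M' = \mu I/\mu M$. It is supported on $Z$ and vanishes at the maximal elements of $Z$. By induction, $\Map(N,M)$ is the fibre of the map of discrete groups $\Hom(\mu N,\mu I) \to \Hom(\mu N,\mu M')$. So \eqref{Eq discrete} is an equivalence.

Finally, suppose that a map $M \to M'$ in $\sP$ induces a surjection $\mu M \to \mu M'$. Then its fibre lies in $\sP$ and is sent by $\mu$ to the kernel. Together with Lemma \ref{Lem injective}\ref{item resolution}, this gives essential surjectivity, by induction on the length of the resolution. It also gives the last statement.
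\end{proof}

We can now prove Theorem \ref{Thm main}.

\begin{Thm}\label{Thm etale}
Let $X$ be a GKM variety with moment graph $\cG$ over any algebraically closed field in which $\ell$ is invertible. There is an equivalence of $S$-cellular categories
\[
\Ind D_S(X) \simeq \sC(\cG) \simeq \Rep \Pi(\cG)
\]
over $D(\Ql)$. In particular, $\Pi(\cG)$ is the fundamental category of $X$, and $(\operatorname{R}\!j_{w*}\Ql)_v \simeq A(v,w)$ as commutative algebras. In the situation of \ref{Par finite field}, Frobenius acts by $q^p$ on the part of $H^*(A(v,w))$ of grade $p$.
\end{Thm}

\begin{proof}
By Lemma \ref{Lem spreading}, we may assume we are in the situation of \ref{Par finite field}. Lemma \ref{Lem Tate} gives an exact symmetric monoidal functor $\sE(\cG) \simeq \sP \to D_S(X)$. By \ref{Par C}, it extends to a tensor functor $\sC\gr(\cG) \to \Ind D_S(X)$. The functor $\mu$ commutes with pullback along $X \to \operatorname{pt}$ and along the fixed points, so this extension does too.

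For a point, the resulting functor $D\gr(R) \to D(\Ql)$ is $\sigma$. Indeed, forgetting the torus corresponds under $\mu$ to $- \otimes_R \Ql$. For the trivial torus, a symmetric monoidal inverse of $\mu$ is given on complexes by $N \mapsto \bigoplus_p N_p(-p)[-2p]$. We therefore obtain a tensor functor
\[
\Phi \colon \sC(\cG) = \sC\gr(\cG) \otimes_{D\gr(R)} D(\Ql) \longrightarrow \Ind D_S(X)
\]
compatible with stalks. It takes the compact generators $B(w)$ to the compact generators $I_w$.

By Lemmas \ref{Lem localisation} and \ref{Lem IC}, the module $\Hom^\bullet(B(v),B(w)) = \Ext_T^*(I_v,I_w)$ is free. So by Lemma \ref{Lem exodromy}\ref{item base change}, the map induced by $\Phi$ on $\Ext^*(B(v),B(w))$ is
\[
\Ext_T^*(I_v,I_w) \otimes_R \Ql \longrightarrow \Ext^*(I_v,I_w).
\]
This is an isomorphism by Lemma \ref{Lem localisation}\ref{item free}. Hence $\Phi$ is an equivalence.

On compact objects, $\sC\gr(\cG) \to \Ind D_S(X)$ factors through $D_{T,S}(X_0)$. By adjunction, the image of $\nabla_w$ there maps to $\operatorname{R}\!j_{w*}\Ql$. This map is an isomorphism, because it is one over $k$. Taking stalks gives the statement on Frobenius.
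\end{proof}

\begin{Cor}\label{Cor Richardson}
Let $G$ be a reductive group over $k$, and let $X_w \cap X^v \subseteq G/B$ be the intersection of a Schubert cell with an opposite cell, where $v \leq w$. Let $A(v,w)$ be the commutative dg algebra over $\mathbf Q$ attached to the labelled Bruhat graph of the interval $[v,w]$. Then
\[
\RG(X_w \cap X^v,\Ql) \simeq A(v,w) \otimes_{\mathbf Q} \Ql
\]
as commutative algebras, for every $\ell$ invertible in $k$. In particular, this graph determines the cohomology ring, the Massey products, and the $\Ql$-prounipotent fundamental group of $X_w \cap X^v$.
\end{Cor}

\begin{proof}
By contraction, $(\operatorname{R}\!j_{w*}\Ql)_v = \RG(N_v \cap X_w,\Ql)$. We have $N_v \cap X_w \cong X_v \times (X_w \cap X^v)$ by \cite[\S1]{KL80}. Now apply Theorem \ref{Thm etale} and Lemma \ref{Lem local}.
\end{proof}

\section{Flag varieties for Coxeter groups}
\begin{Par}\label{Par Coxeter}
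Let $W$ be a Coxeter group of finite rank. Take $K = \mathbf R$, and let $V = \mathfrak h^*$ be the dual of the reflection faithful representation used in \cite{EW}. For a finite lower set $Z \subseteq W$ in the Bruhat order, let $\cG_Z$ be the moment graph on $Z$ with an edge $v \to tv$, labelled by the root $\alpha_t$, whenever $t$ is a reflection and $v < tv$. Exactly $|v|$ edges end at $v$. Their labels are pairwise non-proportional, and we write $p_v$ for their product.

Put $\Pi_Z = \Pi(\cG_Z)$. By Lemma \ref{Lem local}\ref{item convex}, an inclusion $Z \subseteq Z'$ makes $\Pi_Z$ a full subcategory of $\Pi_{Z'}$. We define $\Pi_W$ as the union of the $\Pi_Z$. A \emph{constructible complex} on $\Pi_Z$ is a compact object of $\Rep \Pi_Z = \sC(\cG_Z)$. Equivalently, it is a representation whose stalks have finite-dimensional cohomology.
\end{Par}

\begin{Par}\label{Par Soergel}
For a sheaf $M$ on $\cG_Z$, the module $\Gamma(M)$ is an $R$-bimodule, where the second action of $r \in R$ is multiplication by the section $(v(r))_v$ of $\cO$. We use the following results of Soergel \cite{Soergel}, Fiebig \cite{FiebigCoxeter}, and Elias and Williamson \cite[Thm.\ 1.1]{EW}. Write $(-)^\vee$ for the dual over $R$.
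\begin{enumerate}[label=\normalfont(S\arabic*)]
\item\label{S1} The bimodule $\Gamma(B(w))$ is the indecomposable Soergel bimodule of $w$, shifted to begin in grade $0$. It is free over $R$ and self-dual: $\Gamma(B(w))^\vee(-|w|) \cong \Gamma(B(w))$.
\item\label{S2} The stalk $B(w)_v$ has graded rank $P_{v,w}(q)$. The costalk $B(w)^v$ is free of graded rank $q^{|w|-|v|}P_{v,w}(q^{-1})$.
\end{enumerate}
\end{Par}

\begin{Par}
On $\sC\gr(\cG_Z)$, define the cohomology functor $\RG = \RHom^\bullet(\cO,-)$. It preserves colimits and is $D\gr(R)$-linear. Since we have a tensor product, we can define the \emph{Verdier dual} $\DD M$ by the formula that holds on a compact space:
\[
\RHom^\bullet(N,\DD M) = \RG(N \otimes M)^\vee.
\]
The right side takes colimits in $N$ to limits, so $\DD M$ exists. We make the same definitions in $\sC(\cG_Z)$, with duals over $\mathbf R$.
\end{Par}

The next lemma says that the stratum $v$ has the compactly supported cohomology of an affine space of dimension $|v|$. For Soergel bimodules, it goes back to \cite[\S6]{Soergel}.

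\begin{Lemma}\label{Lem cells}
The functor $\RG$ on $\sC\gr(\cG_Z)$ has a finite filtration with graded pieces $j_v^*(-|v|)$ for $v \in Z$. In particular, if $M$ is admissible, then $\RG(M) = \Gamma(M)$, and this module is free.
\end{Lemma}

\begin{proof}
By Theorem \ref{Thm graph}\ref{item Kb}, it suffices to construct the filtration naturally on BM sheaves $B$. Filter $\Gamma(B)$ by the sections supported on $U_i$, and let $v = v_i$. Such a section vanishes at the source of every edge ending at $v$, so its value at $v$ is divisible by $p_v$. Thus the $i$-th graded piece embeds in $p_vB_v \cong B_v(-|v|)$.

To see that these embeddings are surjective, we may take $B = B(w)$ and compare Hilbert series. By Lemma \ref{Lem injective}\ref{item filtration} and \ref{S2}, the graded rank of $\Gamma(B)$ is $h(q) = \sum_v q^{|w|-|v|}P_{v,w}(q^{-1})$. By \ref{S1}, it equals $q^{|w|}h(q^{-1}) = \sum_v q^{|v|}P_{v,w}(q)$. This is the graded rank of $\bigoplus_v p_vB_v$, as required.

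For admissible $M$, it follows that $\RG(M)$ is a free module in degree $0$. A resolution as in Lemma \ref{Lem injective}\ref{item resolution} identifies it with $\Gamma(M)$.
\end{proof}

\begin{Lemma}\label{Lem duality}
In $\sC\gr(\cG_Z)$, we have $\DD\Delta_w \simeq \nabla_w(|w|)$ and $\DD B(w) \simeq B(w)(|w|)$. If $M$ is compact, then so is $\DD M$, and $M \to \DD\DD M$ is an equivalence. The corresponding statements hold in $\sC(\cG_Z)$.
\end{Lemma}

\begin{proof}
By Lemma \ref{Lem cells}, $\RG(N \otimes \Delta_w) = j_w^*N(-|w|)$. This gives the first formula.

Let $B = B(w)$. Then $\Delta_w$ is a subsheaf of $B \otimes B$, and both $B \otimes B$ and the quotient are admissible. By Lemma \ref{Lem cells}, the inclusion $R(-|w|) = \Gamma(\Delta_w) \subseteq \Gamma(B \otimes B)$ has free cokernel. Choose a retraction $\lambda$. It defines a map $\phi \colon B \to (\DD B)(-|w|)$. Applying $\RHom^\bullet(\Delta_v,-)$ gives
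\[
\phi^v \colon B^v \longrightarrow (p_vB_v)^\vee(-|w|), \qquad b \longmapsto \lambda(b \otimes -).
\]
The twists of the $\Delta_v$ generate, so $\phi$ is an equivalence if all $\phi^v$ are bijective. By \ref{S2}, the two sides have the same Hilbert series, so it suffices to prove injectivity.

Let $Q$ be the fraction field of $R$. For any sheaf $M$, we have $\Gamma(M) \otimes_R Q = \bigoplus_v M_v \otimes_R Q$. So over $Q$, the functional $\lambda$ is a sum of bilinear forms $\lambda_v$ on the spaces $B_v \otimes_R Q$. We must show that these are nondegenerate. The pairing $(s,s') \mapsto \lambda(s \otimes s')$ on $\Gamma(B)$ is balanced for both actions of $R$. With \ref{S1}, it gives a bimodule endomorphism
\[
\Gamma(B) \longrightarrow \Gamma(B)^\vee(-|w|) \cong \Gamma(B).
\]
Since $W$ acts faithfully on $V$, this endomorphism preserves each $B_v \otimes_R Q$. It is nonzero on the line $B_w \otimes_R Q$ because $\lambda_w \neq 0$, so it is not nilpotent. As $\Gamma(B)$ is indecomposable, it is invertible by Fitting's lemma. Hence every $\lambda_v$ is nondegenerate, and $\phi$ is an equivalence.

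The same argument applies to the transposed pairing. The map it defines is the composite of $B \to \DD\DD B$ with a twist of $\DD\phi$, so $B \to \DD\DD B$ is an equivalence. The claims for compact $M$ follow by d\'evissage.

Finally, $\RG(N \otimes M)$ is perfect for compact $M$ and $N$, by Lemma \ref{Lem cells}. So both sides of the formula defining $\DD M$ commute with degrading, by Lemma \ref{Lem exodromy}\ref{item base change}. This proves the statements in $\sC(\cG_Z)$.
\end{proof}

Here is the precise form of Theorem \ref{Thm main Coxeter}.

\begin{Thm}\label{Thm Coxeter}
Let $W$ be a Coxeter group of finite rank, let $Z \subseteq W$ be a finite lower set, and let $v \leq w$ be elements of $Z$. Put $d = |w|-|v|$.
\begin{enumerate}
\item\label{item R} The real homotopy type $\Hom(v,w) = \Spec A(v,w)$ in $\Pi_W$ is connected, and
\[
\sum_{i,p} (-1)^i \dim H^i(A(v,w))_p\, q^p = q^d R_{v,w}(q^{-1}).
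\]
\item\label{item Verdier} The functor $\DD$ is an involution on constructible complexes on $\Pi_Z$. If $Z = W$ is finite with longest element $w_0$, then $\DD\cO \simeq \cO[2|w_0|]$, and the cohomology ring of $\RG(\cO)$ is the coinvariant algebra.
\item\label{item IC} The image $I_w$ of $B(w)$ in $\Rep \Pi_Z$ satisfies the conditions defining an intersection complex. That is, it is supported on $W_{\leq w}$ with stalk $\mathbf R$ at $w$, and for $v < w$ the stalk $j_v^*I_w$ lies in degrees $< d$ and the costalk $\RHom(\Delta_v,I_w)$ lies in degrees $> d$. Moreover,
\[
\sum_i \dim H^i(j_v^*I_w)\, t^i = P_{v,w}(t^2),
\]
and the cohomology of $\RG(I_w)$ is the Soergel module $\Gamma(B(w)) \otimes_R \mathbf R$.
\item\label{item Weyl} If $W$ is the Weyl group of a reductive group $G$ over an algebraically closed field, and $\cG$ is the moment graph of $G/B$ over $\mathbf Q$, then $\Pi_W = \Pi(\cG)_{\mathbf R}$, and $\Pi(\cG)_{\Ql}$ is the fundamental category of $G/B$.
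\end{enumerate}
\end{Thm}

\begin{proof}
\ref{item R} By Theorem \ref{Thm graph}\ref{item coconnective} and \ref{S2}, we have $\dim H^0(A(v,w)) = P_{v,w}(0) = 1$. Write $\chi_{v,w}$ for the left side of the formula. Taking stalks in Theorem \ref{Thm graph}\ref{item nabla} gives
\[
P_{v,w}(q) = \sum_{v \leq x \leq w} \chi_{v,x}(q)\, q^{|w|-|x|}P_{x,w}(q^{-1}).
\]
These equations determine the $\chi_{v,x}$. The identity $q^dP_{v,w}(q^{-1}) = \sum_x R_{v,x}(q)P_{x,w}(q)$ of \cite{KL79}, with $q$ replaced by $q^{-1}$, shows that the polynomials $q^{|x|-|v|}R_{v,x}(q^{-1})$ solve them.

\ref{item Verdier} The first claim is Lemma \ref{Lem duality}. Suppose $Z = W$ is finite. By Lemma \ref{Lem injective}\ref{item extension}, there is a section $\cO \to B(w_0)$ of grade $0$ with value $1$ at $w_0$. All stalks of $B(w_0)$ are $R$, since $P_{x,w_0} = 1$ for all $x$. A section of grade $0$ that is nonzero at the target of an edge is nonzero at its source. Every vertex has a path to $w_0$, so $\cO \cong B(w_0)$. Now use Lemma \ref{Lem duality}, and the fact that the Soergel bimodule of $w_0$ is $R \otimes_{R^W} R$.

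\ref{item IC} By Lemma \ref{Lem exodromy}\ref{item base change}, the stalks, costalks, and cohomology of $I_w$ are obtained by applying $\sigma$ to those of $B(w)$. The claims follow from \ref{S1}, \ref{S2}, and the bound $2\deg P_{v,w} < d$ for $v < w$.

\ref{item Weyl} The real span of the roots of $G$ is the reflection representation of $W$, and the labels of $\cG$ and $\cG_W$ agree up to scalars. Apply Lemma \ref{Lem local}\ref{item scalars} and Theorem \ref{Thm etale}.
\end{proof}

\begin{Rmk}\label{Rmk no space}
Suppose that $W$ has simple reflections $s$ and $t$ whose product has finite order $m \notin \{2,3,4,6\}$. Put $c = 2\cos(\pi/m)$, so that $c^2$ is irrational, and let $Z = \{e,s,t,st,ts\}$. Let $\xi_s \in \Gamma(\cO)$ be the section with values $0,\alpha_s,0,\alpha_s,\alpha_s + c\alpha_t$ in this order, and define $\xi_t$ symmetrically. Let $\xi_{st}$ and $\xi_{ts}$ be the sections with the single nonzero values $p_{st}$ and $p_{ts}$. By Lemma \ref{Lem cells}, these four sections give bases of $H^2(\Pi_Z)$ and $H^4(\Pi_Z)$. Multiplying them, we find
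\[
\xi_s^2 = c\,\xi_{ts}, \qquad \xi_t^2 = c\,\xi_{st}, \qquad \xi_s\xi_t = \xi_{st} + \xi_{ts}
\]
in cohomology. So the only quadratic relation is $\xi_s^2 + \xi_t^2 = c\,\xi_s\xi_t$.

The lines spanned by $\xi_s$ and $\xi_t$ are the kernels of restriction to $\{e,t\}$ and $\{e,s\}$. If $\Pi_W$ were the real homotopy type of a stratified space, these lines and the relation would be defined over $\mathbf Q$. This would force $c^2 \in \mathbf Q$. So no such space exists.
\end{Rmk}

\begin{Par}
All our results use coefficients of characteristic $0$. The proof of Lemma \ref{Lem Tate} needs $q^p \neq 1$ for all $p \neq 0$, which fails modulo $\ell$, so we do not compute the profinite exit path category of a Schubert variety. On the other hand, the obstruction of Remark \ref{Rmk no space} disappears over $\mathbf Z_\ell$ when $c^2 \in \mathbf Z_\ell$. We do not know whether, for such primes, $H_3$ and $H_4$ have flag varieties among the profinite stratified spaces of \cite{BGH}.
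\end{Par}

\end{document}
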